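# Membership Problem in the Affine Group of $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Membership in finitely generated matrix semigroups is decidable in $\mathrm{SL}(2,\mathbb Z)$. In its affine extension $\mathrm{SA}(2,\mathbb Z)=\mathbb Z^2\rtimes \mathrm{SL}(2,\mathbb Z)$, algorithms are known for the identity problem and for membership in subgroups, but membership in semigroups has remained open.

We answer two questions of Dong. Semigroup membership is undecidable in $\mathrm{SA}(2,\mathbb Z)$, even for one fixed semigroup, and it is decidable in $\mathbb Z[\lambda]\rtimes_\lambda\mathbb Z$ for every real quadratic unit $\lambda$. More generally, a finitely generated group of affine transformations of $\mathbb Z^2$ has decidable semigroup membership exactly when it is virtually free or virtually solvable. The proofs describe the paths between two vectors by words and regular languages. We also explain the geometry of the construction and use it to show that vector reachability is undecidable in $\mathrm{SL}(3,\mathbb Z)$.

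## 1 Introduction

Questions about products of matrices were among the first algebraic problems shown to have no algorithmic solution, starting with Markov's work of 1947 [18]. They arise whenever a system evolves by choosing among finitely many linear or affine updates, as in weighted automata, switched systems and programs with integer variables. Three of them are relevant here. In each, $S$ is the semigroup generated by a given finite set of matrices.

- **The membership problem:** Does a given matrix belong to $S$?
- **The identity problem:** Is some nonempty product of the generators equal to the identity?
- **The vector reachability problem:** Given vectors $\mathbf x$ and $\mathbf y$, is $M\mathbf x=\mathbf y$ for some $M\in S$?

For arbitrary $3\times3$ integer matrices, membership and vector reachability are undecidable [20, 14]. In dimension two, membership of the zero matrix was recently shown to be undecidable [23]. These constructions need determinants other than $\pm1$. In $\mathrm{SL}(2,\mathbb Z)$, membership is decidable by a theorem of Choffrut and Karhumäki [6], and vector reachability is decidable by a theorem of Potapov and Semukhin [21]. The first result extends to all nonsingular $2\times 2$ integer matrices [22].

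In $\mathrm{SL}(4,\mathbb Z)$ the membership and identity problems are undecidable, because this group contains a direct product of two nonabelian free groups [19, 1]. That argument is unavailable in lower dimensions: even pairs of binary words do not embed in $\mathrm{SL}(3,\mathbb Z)$ [15].

The special affine group $\mathrm{SA}(2,\mathbb Z)$ lies between $\mathrm{SL}(2,\mathbb Z)$ and $\mathrm{SL}(3,\mathbb Z)$, and the results on it so far have been positive. Subgroup membership is decidable by work of Delgado [8], and Dong proved that the identity problem is NP-complete [9]. In its Heisenberg subgroup, membership is decidable for semigroups [7] and even for rational subsets [3]. Dong [9] left open the membership problem in $\mathrm{SA}(2,\mathbb Z)$. He singled out the subgroups $\mathbb Z[\lambda]\rtimes_\lambda\mathbb Z$ as a difficult case that is open in its own right.

We settle both problems. The first is undecidable (Theorem 11) and the second is decidable (Theorem 12). Together they determine the status of the membership problem in every finitely generated group of affine transformations of $\mathbb Z^2$ (Theorem 13). Theorem 12 covers the fundamental groups of all Anosov torus bundles, so it also contributes to the classification problem for 3-manifold groups raised in [11]. Finally, Theorem 15 shows that the vector reachability theorem of [21] fails in dimension three.

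Our approach resembles the method of [21]: characterize all paths from one vector to another, and replace the numerical problem by a problem on regular languages. For linear maps, this leads to a decidable problem on words. We show that for affine maps it can lead to an undecidable one.

## 2 Preliminaries

We write $\langle X\rangle$ for the semigroup generated by $X$, with the identity included, and $\mathrm{gp}(X)$ for the group generated by $X$. A group has a property *virtually* if a subgroup of finite index has it. A subset of a group is *rational* if it is the image of a regular language.

**Definition 1.** The group $\mathrm{GA}(2,\mathbb Z)$ consists of the maps $g(\mathbf x)=M\mathbf x+\mathbf b$, with $M\in \mathrm{GL}(2,\mathbb Z)$ and $\mathbf b\in\mathbb Z^2$, under composition. We call $\pi(g)=M$ the *linear part* of $g$ and write $\tau_{\mathbf b}$ for the translation by $\mathbf b$. For $\Gamma\le \mathrm{GL}(2,\mathbb Z)$ we put $\mathbb Z^2\rtimes\Gamma=\pi^{-1}(\Gamma)$. The case $\Gamma=\mathrm{SL}(2,\mathbb Z)$ gives $\mathrm{SA}(2,\mathbb Z)$.

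We also identify $g$ with the $3\times 3$ matrix $\begin{bmatrix}M&\mathbf b\\0&1\end{bmatrix}$.

**Definition 2.** The *membership problem* in a group $G$ asks, for a finite set $X\subseteq G$ and an element $g\in G$, whether $g\in\langle X\rangle$.

Our results also hold if the empty product is excluded. The targets in our reductions are never the identity, and $g$ is a nonempty product exactly when $x^{-1}g\in\langle X\rangle$ for some $x\in X$.

**Definition 3.** An *affine automaton* is a finite directed graph whose edges are labelled by elements of $\mathrm{SA}(2,\mathbb Z)$. A path with successive labels $g_1,\dots,g_n$ has *value* $g_n\cdots g_1$. The automaton is *proper* if no nonempty closed path has a value with linear part $I$.

We call $A\in\mathrm{SL}(2,\mathbb Z)$ *hyperbolic* if its trace exceeds $2$. Its eigenvalues $\lambda>1$ and $\lambda^{-1}$ are then irrational. There are independent linear forms $\xi,\eta$ with coefficients in $\mathbb Q(\lambda)$ such that
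$$\xi(A\mathbf x)=\lambda\,\xi(\mathbf x),\qquad \eta(A\mathbf x)=\lambda^{-1}\eta(\mathbf x).$$
Since $A$ preserves no rational line, both forms are injective on $\mathbb Q^2$. The same forms serve for all positive powers of $A$. We put $\|\mathbf x\|=\max(|\xi(\mathbf x)|,|\eta(\mathbf x)|)$.

We use the fact that $\mathrm{GL}(2,\mathbb Z)$ is virtually free, and the following results.

**Theorem 4.**

1. *Membership in rational subsets is decidable in finitely generated free groups [2] and in the Heisenberg group of upper unitriangular $3\times3$ integer matrices [3], hence also in $\mathbb Z^2$. Its decidability passes from a finitely generated group to any group containing it with finite index [13].*
2. *Membership in finitely generated subgroups is decidable in virtually polycyclic groups [17].*

Here is an outline of the proofs. For a hyperbolic matrix $A$ of large trace, a vector $\sum_i A^i\mathbf d_i$ with small "digits" $\mathbf d_i$ behaves like a tape, and multiplication by $A$ shifts this tape. A second matrix $C$ splits into a part that commutes with $A$ and a part that inverts $A$. Thus $C$ superimposes the tape on its mirror image. Two reflections in different centres compose to a translation, so an affine automaton can compare a word with a shifted copy of itself. This is enough to check a computation of a Turing machine.

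To pass from reachability to membership, we use the central observation of [21]. The solutions of $M\mathbf x=\mathbf y$ form a coset of a stabilizer, and this coset is described by a regular language. In [21] this transfers decidability from rational subsets to reachability. We use it to transfer undecidability in the opposite direction. Uniqueness of reduced words then lets us remove the states of the automaton.

If the matrix $C$ is unavailable, a product of generators is a walk along the tape. Walks that visit each position boundedly often are described by a regular language, and we show that they suffice to decide membership.

## 3 Main results

We begin with three elementary lemmas. The first says that expansions in a large base have no cancellation.

**Lemma 5.** *Let $0<c\le c'$, and let $A$ be hyperbolic with $\lambda\ge1+2c'/c$. Let $\mathbf y=\sum_{k=i}^{j}A^k\mathbf d_k$, where $\mathbf d_i,\mathbf d_j\ne\mathbf 0$ and every nonzero $\mathbf d_k\in\mathbb R^2$ satisfies $|\xi(\mathbf d_k)|,|\eta(\mathbf d_k)|\in[c,c']$. Then*
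$$\lambda^{-j}|\xi(\mathbf y)|\in[c/2,\,2c'],\qquad \lambda^{i}|\eta(\mathbf y)|\in[c/2,\,2c'].$$
*In particular, $\mathbf y\neq\mathbf 0$.*

*Proof.* The number $\lambda^{-j}\xi(\mathbf y)$ differs from $\xi(\mathbf d_j)$ by at most $c'/(\lambda-1)\le c/2$. The same holds for $\lambda^i\eta(\mathbf y)$ and $\eta(\mathbf d_i)$. ∎

The next lemma is the classical decomposition of a quaternion algebra over a quadratic subfield, written for matrices.

**Lemma 6.** *Let $A_0,C\in\mathrm{SL}(2,\mathbb Z)$ freely generate a free group, with $A_0$ hyperbolic. Then $C=P+R$ for rational matrices $P,R$ such that*
$$PA_0=A_0P,\qquad RA_0=A_0^{-1}R.$$
*Moreover, there is $\mathbf v\in\mathbb Z^2$ such that $\mathbf p=P\mathbf v$ and $\mathbf r=R\mathbf v$ are linearly independent integer vectors.*

*Proof.* Let $\theta$ be the trace of $A_0$ and let $W=A_0-A_0^{-1}$. Then $A_0^{\pm1}=(\theta I\pm W)/2$ and $W^2=(\theta^2-4)I$. Put
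$$P=\tfrac12(C+WCW^{-1}),\qquad R=\tfrac12(C-WCW^{-1}).$$
We have $PW=WP$ and $RW=-WR$, which gives the two relations.

Neither $P$ nor $R$ is zero, because $CA_0\ne A_0^{\pm1}C$. The kernel of $P$ is a rational $A_0$-invariant subspace, so $P$ is invertible. The nonzero matrix $P^{-1}R$ anticommutes with $W$, so it is not scalar. Hence some nonzero rational vector is not one of its eigenvectors. A suitable integer multiple of that vector is the required $\mathbf v$. ∎

**Lemma 7.** *If $\Gamma\le\mathrm{GL}(2,\mathbb Z)$ is not virtually cyclic, then it contains an infinite sequence of hyperbolic matrices that freely generate a free group.*

*Proof.* The group $\Gamma\cap\mathrm{SL}(2,\mathbb Z)$ has a nonabelian free subgroup $F$. Let $U,V$ be the squares of two of its basis elements. Both have trace at least $2$. If neither is hyperbolic, they are noncommuting unipotent matrices, and then $\operatorname{tr}(U^nV)=2+\kappa n$ for all $n\in\mathbb Z$, with $\kappa\ne0$. So in every case $F$ contains a hyperbolic matrix $A_0$.

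Take $B\in F$ that does not commute with $A_0$. Then $A_0,B$ freely generate a free group, and so do the matrices $B^iA_0B^{-i}$ for $i\ge0$. ∎

For words $u,w$ of equal length, let $u\times w$ be the word of pairs $(u_1,w_1)(u_2,w_2)\cdots$. We need the following version, with a fixed language, of the shift problem of Endrullis, Shallit and Smith [10].

**Proposition 8.** *There are a finite set $\Sigma$ of positive integers and a regular language $L$ of nonempty words over*
$$\Pi=\{(a,b)\in(\Sigma\cup\{0\})^2:\ a\ne b\}$$
*such that $(a,b)\mapsto a-b$ is injective on $\Pi$ and the following set is undecidable:*
$$H=\{z\in\Sigma^+:\ (0^{2t}u)\times(u\,0^{2t})\in L\text{ for some }u\in\Sigma^*z\text{ and }t\ge1\}.$$

*Proof.* The proof is given in Appendix A. ∎

We now express $H$ as a reachability problem. Fix $A_0,C,\mathbf v,\mathbf p,\mathbf r$ as in Lemma 6. Let $A=A_0^m$, with $m$ so large that Lemma 5 applies to the finite set of digits
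$$\{\alpha\mathbf p+\beta\mathbf r:\ \alpha,\beta\in\mathbb Z,\ \ |\alpha|,|\beta|\le2\max\Sigma\}.\tag{1}$$
For a word $u=u_1\cdots u_n$ over $\Sigma\cup\{0\}$, put $u_i=0$ when $i\notin\{1,\dots,n\}$, and define $[u]=\sum_i u_iA^i\mathbf v$. Lemma 6 gives
$$C[u]=\sum_{i\in\mathbb Z}A^i\,(u_i\,\mathbf p+u_{-i}\,\mathbf r).\tag{2}$$

Take a finite automaton for $L$ without empty transitions, with state set $Q_L$. The affine automaton $\mathcal A$ has the states $Q_L$, three new states $s,e,f$, and the following edges.

| Edge | Label |
|---|---|
| $s\to s$, one for each $a\in\Sigma$ | $\mathbf x\mapsto A(\mathbf x+a\mathbf v)$ |
| $s\to$ the initial state of $Q_L$ | $C$ |
| each transition of $Q_L$ reading $(a,b)$ | $\mathbf x\mapsto A^{-1}\mathbf x+(a-b)\mathbf p$ |
| each final state of $Q_L$ $\to e$ | $I$ |
| $e\to e$ | $A$ |
| $e\to f$ | $C^{-1}$ |
| $f\to f$, one for each $a\in\Sigma\cup\{0\}$ | $\mathbf x\mapsto A^{-1}\mathbf x-a\mathbf v$ |

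A closed path of length $n$ has linear part $A^{\pm n}$, so $\mathcal A$ is proper.

**Proposition 9.** *A word $z\in\Sigma^+$ belongs to $H$ if and only if the value of some path of $\mathcal A$ from $s$ to $f$ maps $[z]$ to $\mathbf 0$.*

*Proof.* A loop at $s$ maps $[u]$ to $[au]$. So these loops take $[z]$ precisely to the vectors $[u]$ with $u\in\Sigma^*z$. The loops at $f$ with successive letters $w_1,\dots,w_j$ map a vector to $\mathbf 0$ exactly when that vector is $[w_1\cdots w_j]$.

Suppose that the part of the path in $Q_L$ reads $(a_1,b_1)\cdots(a_\ell,b_\ell)\in L$. Put $h_i=a_i-b_i$ for $1\le i\le\ell$, and $h_i=0$ otherwise. This part of the path maps $\mathbf x$ to $A^{-\ell}(\mathbf x+\sum_i h_iA^i\mathbf p)$. If the loop at $e$ is used $k$ times and $t=\ell-k$, then the whole path maps $[z]$ to $\mathbf 0$ if and only if
$$C[u]+\sum_i h_iA^i\mathbf p=A^tC[w].$$
By (2), this equation says that
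$$\sum_{i\in\mathbb Z}A^i\big((u_i+h_i-w_{i-t})\,\mathbf p+(u_{-i}-w_{t-i})\,\mathbf r\big)=\mathbf 0.$$
All digits here belong to the set (1), so by Lemma 5 the sum vanishes only if each digit does. As $\mathbf p$ and $\mathbf r$ are independent, the equation is equivalent to
$$w_i=u_{i-t}\quad\text{and}\quad h_i=u_{i-2t}-u_i\qquad\text{for all }i\in\mathbb Z.\tag{3}$$

Suppose that $z\in H$, with witnesses $u$ and $t$. We satisfy (3) by reading $(0^{2t}u)\times(u0^{2t})$ and taking $w=0^tu$ and $k=|u|+t$.

Conversely, suppose that (3) holds. We know that $u_i\ne0$ exactly for $1\le i\le|u|$, that $h_i\ne0$ exactly for $1\le i\le\ell$, and that both ranges are nonempty. If $t=0$, then all $h_i$ vanish. If $t<0$, then $h_{1+2t}=u_1\ne0$ at a negative index. Both are impossible, so $t\ge1$.

The last nonzero term of $h$ now has index $|u|+2t$, so $\ell=|u|+2t$. For $1\le i\le\ell$, the pair $(u_{i-2t},u_i)$ has the same nonzero difference as $(a_i,b_i)$, and therefore equals it. Hence $(0^{2t}u)\times(u0^{2t})\in L$ and $z\in H$. ∎

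Next we remove the states. Encoding states by extra free generators is a standard device (compare [1, 16]). Here these generators are free only in the linear part, which is why properness is needed.

**Proposition 10.** *Let $\mathcal B$ be a proper affine automaton whose labels have linear parts in $\mathrm{gp}(A,C)$. Suppose that $A$, $C$ and matrices $D_q\in\mathrm{SL}(2,\mathbb Z)$, one for each state $q$, freely generate a free group. Put*
$$X=\{D_{q'}\,g\,D_q^{-1}:\ \mathcal B\text{ has an edge from }q\text{ to }q'\text{ labelled }g\}.$$
*Then for distinct states $s,f'$ and any $\mathbf b\in\mathbb Z^2$, we have $D_{f'}\tau_{\mathbf b}D_s^{-1}\in\langle X\rangle$ if and only if some path from $s$ to $f'$ has value $\tau_{\mathbf b}$.*

*Proof.* Along a path the inner factors $D_q^{\pm1}$ cancel, which gives one direction.

For the other, take a product equal to $D_{f'}\tau_{\mathbf b}D_s^{-1}$. Read its edges from right to left and cut this sequence into maximal paths. Let the $j$-th path go from $q_j$ to $q_j'$ and have value $g_j$. Comparing linear parts gives
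$$D_{q_n'}\pi(g_n)D_{q_n}^{-1}\cdots D_{q_1'}\pi(g_1)D_{q_1}^{-1}=D_{f'}D_s^{-1}.$$
Write each $\pi(g_j)$ as a reduced word in $A,C$. By maximality, $q_{j+1}\ne q_j'$. By properness, $\pi(g_j)=I$ is possible only if $q_j\ne q_j'$. So the left side is a reduced word.

It follows that $n=1$, $q_1=s$ and $q_1'=f'$. The original equality then gives $g_1=\tau_{\mathbf b}$. ∎

We can now prove the main theorems.

**Theorem 11.** *If $\Gamma\le\mathrm{GL}(2,\mathbb Z)$ is not virtually cyclic, then there is a fixed finite set $X\subseteq\mathbb Z^2\rtimes\Gamma$ such that membership in $\langle X\rangle$ is undecidable. In particular, the membership problem in $\mathrm{SA}(2,\mathbb Z)$ is undecidable.*

*Proof.* Take $A_0$, $C$ and the matrices $D_q$ from the sequence in Lemma 7. They still freely generate a free group after $A_0$ is replaced by $A=A_0^m$. Let $F=\mathrm{gp}(A,C)$.

The solutions $g\in\mathbb Z^2\rtimes F$ of the equation $g(\mathbf x)=\mathbf 0$ form the coset $F\tau_{-\mathbf x}$. Thus
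$$g(\mathbf x)=\mathbf 0\iff Mg=\tau_{-\mathbf x}\ \text{ for some }M\in F.\tag{4}$$
We describe $F$ by its regular language of reduced words. Add to $\mathcal A$ a state for each of the letters $A^{\pm1},C^{\pm1}$. The state of a letter is entered by edges labelled with that letter, from $f$ and from the states of all letters except its inverse. Add also a state $f'$, entered by edges labelled $I$ from $f$ and from these four states. Call the result $\mathcal B$.

Every new nonempty closed path spells a nonempty reduced word, so $\mathcal B$ is proper. The values of its paths from $s$ to $f'$ are the products $Mg$, where $M\in F$ and $g$ is the value of a path of $\mathcal A$ from $s$ to $f$. Let $X$ be the set given by Proposition 10. By (4) and Propositions 9 and 10,
$$z\in H\iff D_{f'}\,\tau_{-[z]}\,D_s^{-1}\in\langle X\rangle.$$
The set $X$ does not depend on $z$, and $H$ is undecidable. ∎

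With essentially only one hyperbolic matrix available, the answer changes.

**Theorem 12.** *Suppose that $\Gamma\le\mathrm{GL}(2,\mathbb Z)$ has a subgroup of finite index generated by a hyperbolic matrix. Then the membership problem in $\mathbb Z^2\rtimes\Gamma$ is decidable. In particular, it is decidable in $\mathbb Z[\lambda]\rtimes_\lambda\mathbb Z$ for every real quadratic unit $\lambda$.*

*Proof.* The first statement is proved in Appendix B. For the second, multiplication by $\lambda$ acts on $\mathbb Z[\lambda]\cong\mathbb Z^2$ by a matrix whose square is hyperbolic. ∎

**Theorem 13.** *Let $G$ be a finitely generated subgroup of $\mathrm{GA}(2,\mathbb Z)$. If $G$ is virtually free or virtually solvable, then its membership problem is decidable. Otherwise $G$ contains a fixed finitely generated semigroup with undecidable membership.*

*Proof.* Let $\Gamma=\pi(G)$ and $\Lambda=\{\mathbf b:\tau_{\mathbf b}\in G\}$. If $\Lambda=\{\mathbf 0\}$, then $G\cong\Gamma$ is virtually free and Theorem 4 applies.

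If $\Gamma$ is virtually cyclic, then $G$ is virtually solvable. In this case $\Gamma$ has a subgroup of finite index generated by one matrix of determinant $1$ and trace at least $2$. If the trace is $2$, this matrix is conjugate in $\mathrm{GL}(2,\mathbb Z)$ to an upper unitriangular one. Then $G$ virtually embeds in the Heisenberg group, and Theorem 4 applies. If the trace exceeds $2$, Theorem 12 applies.

In the remaining case, Lemma 7 gives a free subgroup $F\le\Gamma$ of rank two generated by hyperbolic matrices. The group $\Lambda$ is nonzero and $F$-invariant, so it has rank two. Lifting a basis of $F$ to $G$ gives a subgroup $\Lambda\rtimes F$. Thus $G$ contains both $\mathbb Z^2$ and a nonabelian free group, and it is neither virtually free nor virtually solvable.

A choice of basis of $\Lambda$ identifies $\Lambda\rtimes F$ with a group covered by Theorem 11. An isomorphism between finitely generated groups of integer matrices is computable, so undecidability carries over to $G$. ∎

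The reduction in Theorem 11 is a many-one reduction from the halting problem, so the semigroup $\langle X\rangle$ is complete among recursively enumerable sets. We do not claim a complexity bound for the algorithm of Theorem 12.

## 4 Geometric interpretation and extensions

Formula (2) says that $C$ acts as a half-transparent mirror at position $0$ of the tape. It leaves a copy of $u$ on the track $\mathbf p$ and puts a reversed copy on the track $\mathbf r$. In $A^tC[w]$ the mirror stands at position $t$. The automaton $\mathcal A$ requires the two reversed copies to coincide, which forces the direct copies to lie $2t$ positions apart. For $|u|=n$ the picture is as follows.

| Vector | Reversed copy of $u$, track $\mathbf r$ | Mirror | Direct copy of $u$, track $\mathbf p$ |
|---|---|---|---|
| $C[u]$ | $-n,\dots,-1$ | $0$ | $1,\dots,n$ |
| $A^tC[0^tu]$ | $-n,\dots,-1$ | $t$ | $2t+1,\dots,2t+n$ |

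Algebraically, this is the identity $A^tCA^t-C=(A^{2t}-I)P$.

Proposition 9 can also be read as a statement about programs.

**Corollary 14.** *There is a fixed nondeterministic program with two integer variables, no tests, and only the instructions*
$$x:=x\pm y,\qquad y:=y\pm x,\qquad x:=x\pm1,$$
*for which it is undecidable whether a given input can reach the final location with $x=y=0$.*

*Proof.* These instructions generate $\mathrm{SA}(2,\mathbb Z)$. Replace every edge of $\mathcal A$ by a sequence of them. ∎

Without the instruction $x:=x\pm1$, the same question is decidable for every program, by the generalized vector reachability theorem of [21].

One more coordinate allows us to remove the control states from the reachability problem as well. Proposition 10 does not help here, because the linear part of the product is no longer prescribed. Instead, we arrange that every use of an edge in the wrong state enlarges the third coordinate irreversibly. Making a wrong step irreparable is also the strategy of [23], where it is achieved with denominators.

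**Theorem 15.** *There are a fixed finite set $Y\subseteq\mathrm{SL}(3,\mathbb Z)$ and a fixed vector $\mathbf y_0\in\mathbb Z^3$ such that it is undecidable, given $\mathbf x\in\mathbb Z^3$, whether $M\mathbf x=\mathbf y_0$ for some $M\in\langle Y\rangle$.*

The geometric fact behind this theorem is that the points produced by $\mathcal A$ stay away from certain lines.

**Lemma 16.** *For all sufficiently large $m$ there are points $\mathbf o_q\in\mathbb Q^2$, one for each state of $\mathcal A$, closed discs $U_q$ of positive radius centred at them, a rational linear form $\psi$, and $\varepsilon>0$ with the following properties. First, $\psi(\mathbf o_q-\mathbf o_{q'})\ne0$ for $q\ne q'$. Second,*
$$|\psi(\mathbf z-\mathbf o_{q'})|\ge\varepsilon(1+\|\mathbf z\|)\tag{5}$$
*in each of these situations:*

1. *$\mathbf z=g(\mathbf y)$, where $\mathbf y\in U_q$ and $g$ is the value of a nonempty path from $q$ to $q'$;*
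2. *$\mathbf z=g([z])$, where $z\in\Sigma^+$ and $g$ is the value of a possibly empty path from $s$ to $q'$.*

*Proof.* The proof is given in Appendix C. ∎

*Proof of Theorem 15.* Take $m$ large enough for Proposition 9 and Lemma 16. Write $\hat{\mathbf y}=(\mathbf y,1)\in\mathbb R^3$, and define linear forms on $\mathbb R^3$ by $\Psi_q(\mathbf y,\zeta)=\psi(\mathbf y-\zeta\mathbf o_q)$. Since $\Psi_q(\hat{\mathbf o}_q)=0$, the matrix
$$E_q=I+n\,\hat{\mathbf o}_q\Psi_q$$
has determinant $1$ and inverse $I-n\,\hat{\mathbf o}_q\Psi_q$. We take $n$ to be a large positive integer that clears all denominators.

For $q\ne q'$, call $E_q^{-1}E_{q'}$ a *mismatch*. We have
$$E_q^{-1}E_{q'}\,\hat{\mathbf z}=-n^2\,\Psi_q(\hat{\mathbf o}_{q'})\,\Psi_{q'}(\hat{\mathbf z})\,\hat{\mathbf o}_q+O\big(n(1+\|\mathbf z\|)\big),$$
where $\Psi_q(\hat{\mathbf o}_{q'})\neq0$ and the implied constant is independent of $n$ and $\mathbf z$. So we can fix $n$ such that, for every $\mathbf z$ satisfying (5),
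$$E_q^{-1}E_{q'}\,\hat{\mathbf z}=\rho\,\hat{\mathbf y}\quad\text{with }\mathbf y\in U_q\text{ and }|\rho|\ge2.\tag{6}$$

Let $Y$ consist of the matrices $E_{q'}gE_q^{-1}$, one for each edge of $\mathcal A$ from $q$ to $q'$ with label $g$. Put $\mathbf x=E_s\widehat{[z]}$ and $\mathbf y_0=E_f\hat{\mathbf 0}$. If $z\in H$, then the path from Proposition 9 gives $M\in\langle Y\rangle$ with $M\mathbf x=\mathbf y_0$.

Conversely, suppose that $M\mathbf x=\mathbf y_0$ with $M\in\langle Y\rangle$. Cut the product into maximal paths. Then $E_f^{-1}ME_s$ is a product of path values and mismatches, and it maps $\widehat{[z]}$ to $\hat{\mathbf 0}$.

The first mismatch to act, if there is one, acts in situation 2 of Lemma 16. By (6) and induction, each later mismatch acts on a multiple of a vector $\hat{\mathbf z}$ in situation 1. Thus every mismatch at least doubles the absolute value of the third coordinate, while path values preserve it.

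This coordinate starts and ends at $1$, so there is no mismatch. The product therefore comes from a single path from $s$ to $f$, and $z\in H$ by Proposition 9. ∎

Two related questions are not decided by our arguments: vector reachability in $\mathrm{SA}(2,\mathbb Z)$ without control states, and membership in rational subsets of the groups in Theorem 12.

## Appendix A. Proof of Proposition 8

Fix a universal deterministic Turing machine whose tape is infinite to the left only. A nonempty input $x$ is written at the right end of the tape. The head starts on the first letter of $x$, in state $q_0$, and never moves past the right end.

We write a configuration as a word $\alpha q\beta$, with the head on the first letter of $\beta$, and allow any number of blanks $\square$ on the left. The initial configurations for $x$ are the words in $\square^*q_0x$. For configurations of equal length, $c\vdash c'$ means that one step leads from $c$ to $c'$. Such words differ only next to the state symbol, so the following language is regular:
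$$L_0=\{0^{|c|+1}\times\#c:\ c\text{ halting}\}\cdot\{\#c'\times\#c:\ c\vdash c'\}^*\cdot\{\#c\times0^{|c|+1}:\ c\text{ initial}\}.$$
Here $\#$ and $0$ are new symbols. Let $\Sigma_0$ consist of the tape symbols, the states and $\#$.

Suppose that the machine halts on $x$. After padding with blanks, its computation is a sequence $c_0\vdash\dots\vdash c_k$ of words of a common odd length $2t-1$. The word $u=\#c_k\cdots\#c_0$ ends with $q_0x$ and satisfies $(0^{2t}u)\times(u0^{2t})\in L_0$.

Conversely, suppose that $u\in\Sigma_0^*q_0x$ and $(0^{2t}u)\times(u0^{2t})\in L_0$. Deleting the zeros from the two tracks gives
$$\#c_k'\cdots\#c_0'=u=\#c_k\cdots\#c_0,$$
where $c_k$ is halting, $c_0'$ is initial, and $c_{i-1}\vdash c_i'$ for $1\le i\le k$. Hence $c_i=c_i'$ for all $i$. Since $q_0x$ contains no $\#$, it is a suffix of $c_0$. So the machine halts on $x$.

It remains to make the two entries of each pair different. Let $\Sigma$ contain a red and a blue copy of each letter of $\Sigma_0$. Let $L$ consist of the words over $\Pi$ that belong to $L_0$ after the colours are erased. In the word $u$ built from a halting computation, colour the blocks $\#c_i$ alternately, with $\#c_0$ red. Then every pair lies in $\Pi$. Thus the red copy of $q_0x$ belongs to $H$ exactly when the machine halts on $x$.

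Finally, rename the letters of $\Sigma$ as $2^i-1$ for $1\le i\le|\Sigma|$, and note that $0=2^0-1$. A nonzero difference $2^i-2^j$ determines $i$ and $j$, so $a-b$ is injective on $\Pi$. ∎

## Appendix B. Proof of Theorem 12

We follow Dong's suggestion [9] to use base-$\lambda$ expansions in the way that base-$q$ expansions are used for Baumslag–Solitar groups in [5]. Thin walks come from [5]. The pumping of translations towards the eigendirections comes from [9].

We are given $X$ and $g$, and we put $S=\langle X\rangle$. We may assume that the identity is not in $X$ and, by Theorem 4, that $g\in\mathrm{gp}(X)$.

Choose a hyperbolic $A$ such that $\mathrm{gp}(A)$ is normal and of finite index in $\Gamma$. Let $\Gamma_0$ be the centralizer of $A$ in $\Gamma$. For $\gamma\in\Gamma_0$ we have $\xi\circ\gamma=\mu(\gamma)\xi$ and $\eta\circ\gamma=\pm\mu(\gamma)^{-1}\eta$, where $\mu$ is a homomorphism to $\mathbb R^*$. It is injective, because $\xi$ is injective on $\mathbb Z^2$. Likewise, $|\mu(\gamma)|=1$ only for $\gamma=\pm I$. The image of $|\mu|$ contains $\lambda^{\mathbb Z}$ with finite index, so it is cyclic. We abbreviate $\mu(\pi(h))$ to $\mu(h)$.

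An element of $\Gamma\setminus\Gamma_0$ conjugates $A$ to $A^{-1}$. Hence it swaps the two eigenlines and has finite order, and conjugation by it inverts $|\mu|$.

**Reduction to the case $\pi(S)=\Gamma$.** Suppose first that $\pi(X)\subseteq\Gamma_0$ and that $\log|\mu|$ does not take both positive and negative values on $X$. We argue as in [7, 3]. Let $X_0$ be the set of generators with linear part $\pm I$. The value $|\mu(g)|$ bounds the number of other factors in any factorization of $g$. For each possible sequence $x_1,\dots,x_k$ of these factors, put $h_j=x_1\cdots x_j$ and test whether
$$gh_k^{-1}\in\langle X_0\rangle\langle h_1X_0h_1^{-1}\rangle\cdots\langle h_kX_0h_k^{-1}\rangle.$$
The right side is a rational subset of $\mathbb Z^2\rtimes\{\pm I\}$, so Theorem 4 applies.

In all other cases $\pi(S)$ is a group. Indeed, its elements of finite order are invertible in it. If $\gamma\in\pi(S)$ has infinite order, then $\pi(S)$ contains an element $\gamma'\in\Gamma_0$ on which $\log|\mu|$ has the opposite sign. This is either the linear part of a generator, or a conjugate of $\gamma$ by an element of $\pi(X)\setminus\Gamma_0$. Then $\gamma^i\gamma'^j=\pm I$ for some $i,j\ge1$, so $\gamma$ is invertible in $\pi(S)$.

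By enumeration, we either find that $\pi(S)$ is finite or find a positive power of $A$ in it. If it is finite, we store the linear part in the states of an automaton and obtain a rational subset problem in $\mathbb Z^2$. Otherwise we replace $A$ by this power and $\Gamma$ by $\pi(S)$. By working in the finite quotient by $\mathrm{gp}(A)$, we compute a finite set $\Theta\ni I$ such that every element of $\Gamma$ is uniquely $A^i\theta$ with $\theta\in\Theta$. We call $i$ its *level*.

**Thin walks.** Consider the graph with vertex set $\Gamma$ that has, for each $\gamma\in\Gamma$ and $x\in X$, an edge from $\gamma$ to $\gamma\pi(x)$ of *weight* $\gamma\,x(\mathbf 0)\in\mathbb Z^2$. A walk from $\gamma$ that spells $x_1\cdots x_n$ has total weight $\gamma\,(x_1\cdots x_n)(\mathbf 0)$. So the factorizations of $g$ are the walks from $I$ to $\pi(g)$ of weight $g(\mathbf 0)$. A walk is *$k$-thin* if it visits no vertex more than $k$ times.

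**Lemma 17.** *Given $k$, vertices $\gamma_0,\gamma_1$ and vectors $\mathbf m,\mathbf y\in\mathbb Z^2$, one can compute which of the signs $-,0,+$ are taken by $\xi(\mathbf w+\gamma\mathbf m-\mathbf y)$. Here $\mathbf w$ is the weight of a $k$-thin walk from $\gamma_0$ to $\gamma_1$, and $\gamma$ is a vertex of that walk. The same holds for $\eta$.*

*Proof.* Encode the walk and the vertex $\gamma$ by a word with one letter for each level in a finite interval containing $0$ and all visited levels. The letter at level $i$ records how often each edge leaving that level is used. It also marks those of $I,\gamma_0,\gamma_1,\gamma$ that lie at this level. The alphabet is finite, and edges change the level by a bounded amount.

By Euler's theorem, a multiset of edges comes from a walk from $\gamma_0$ to $\gamma_1$ through $\gamma$ exactly when two conditions hold. The degrees must satisfy the usual balance equations, and the edges together with these three vertices must form a connected graph. These conditions, thinness, and the prescribed positions of $\gamma_0,\gamma_1$ relative to $I$ are expressible in monadic second-order logic on the word. So the encodings form an effectively regular language [4].

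Now $\mathbf w+\gamma\mathbf m-\mathbf y=\sum_iA^i\mathbf d_i$, where $\mathbf d_i\in\mathbb Z^2$ depends only on the letter at level $i$. The sign of $\xi$ on this sum is computed by a finite automaton, as is usual for Pisot bases [12]. Read the word from the top level down, starting with $\mathbf z=\mathbf 0$ and updating $\mathbf z\leftarrow A\mathbf z+\mathbf d_i$. At the end, $\xi(\mathbf z)$ has the required sign.

Let $c$ bound $\|\mathbf d\|$ for all possible digits. Then $|\eta(\mathbf z)|\le c/(1-\lambda^{-1})$ throughout. Once $|\xi(\mathbf z)|>c/(\lambda-1)$, this inequality persists and the sign never changes. So the automaton needs only the integer points of a bounded parallelogram and two sink states. Intersecting the two regular languages and testing emptiness proves the claim.

For $\eta$, replace $A$ by $A^{-1}$. ∎

Taking $\mathbf m=\mathbf 0$ and the sign $0$, we can in particular decide whether $g$ has a $k$-thin factorization.

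**The cone of translations.** Let $\mathcal T=\{\mathbf b:\tau_{\mathbf b}\in S\}$ and $\Lambda=\mathcal T-\mathcal T$. Let $K\subseteq\mathbb R^2$ be the closed convex cone generated by $\mathcal T$.

**Lemma 18.** *The sets $K$ and $\Lambda$ are $\Gamma$-invariant. We have $\mathrm{gp}(X)=\{\tau_{\mathbf b}h:\mathbf b\in\Lambda,\ h\in S\}$, and the translations in $\mathrm{gp}(X)$ are exactly those by $\Lambda$. In the coordinates $(\xi,\eta)$, the cone $K$ is the origin, a quadrant, a coordinate half-plane or the plane, and it can be computed.*

*Proof.* For $h\in S$, choose $h'\in S$ such that $hh'$ is a translation $\tau_{\mathbf c}$. For $\mathbf b\in\mathcal T$ and $n\ge0$,
$$h\,\tau_{\mathbf b}^{\,n}\,h'=\tau_{n\pi(h)\mathbf b+\mathbf c}.$$
So $\pi(h)\mathbf b$ lies in both $\Lambda$ and $K$, which proves invariance. The description of $\mathrm{gp}(X)$ follows from $h^{-1}=h'\tau_{-\mathbf c}$. It implies the claim about translations.

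If $\mathbf y\in K$, then the limits of $\lambda^{-n}A^{n}\mathbf y$ and $\lambda^{-n}A^{-n}\mathbf y$ also lie in $K$. These are the two eigencomponents of $\mathbf y$. Hence $K$ is the product of its projections to the axes. As the axes contain no nonzero integer point, $K$ has one of the listed shapes. It is determined by the nonzero signs that $\xi$ and $\eta$ take on $\mathcal T$.

The weight of every closed walk lies in $\Gamma\mathcal T\subseteq K$. Conversely, every element of $\mathcal T$ is a sum of weights of simple cycles, and these are $2$-thin. Multiplication by a power of $A$ moves the base point of a cycle into $\Theta$ without changing signs. So the signs can be found by applying Lemma 17 to $2$-thin closed walks at the vertices of $\Theta$. ∎

We treat the possible cones in turn, using the following observation. If a shortest factorization of $g$ is not $k$-thin, then cutting it at $k+1$ visits to one vertex gives
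$$g=h\,\tau_{\mathbf b_1+\dots+\mathbf b_k}\,h',\qquad h,h'\in S,\quad \mathbf b_j\in\mathcal T\setminus\{\mathbf 0\}.\tag{7}$$

**Case 1: $K$ is the origin or the plane.** Then $\mathcal T$ is a group. Indeed, if $K$ is the plane, the convex cone generated by $\mathcal T$ is dense and hence is the whole plane. For $\mathbf b\in\mathcal T$ we get $-n\mathbf b\in\mathcal T$ for some $n\ge1$, and so $-\mathbf b=(n-1)\mathbf b-n\mathbf b\in\mathcal T$. By Lemma 18, $S=\mathrm{gp}(X)$, and therefore $g\in S$.

**Case 2: $K$ is a quadrant.** Change the signs of $\xi,\eta$ so that both are nonnegative on $K$. Compute the minimum $\delta>0$ of $\xi+\eta$ on the nonzero integer points of $K$. Find $g'\in S$ such that $gg'$ is a translation $\tau_{\mathbf c}$.

If (7) holds, then $hh'g'=\tau_{\mathbf c'}$ with $\mathbf c'\in\mathcal T$, and $\mathbf c=\mathbf c'+\sum_j\pi(h)\mathbf b_j$. Hence $k\delta\le(\xi+\eta)(\mathbf c)$. Choose $k\ge1$ that violates this inequality. Then $g\in S$ if and only if $g$ has a $k$-thin factorization, which is decidable.

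**Case 3: $K$ is a half-plane.** After inverting $A$ and changing a sign if necessary, we have $K=\{\xi\ge0\}$. Since $\Gamma$ preserves $K$, it centralizes $A$ and $\mu>0$ on it. In this case many returns to one vertex create enough slack to correct any error.

**Lemma 19.** *One can compute $\mathbf m\in\mathbb Z^2$ and $k\ge1$ such that:*

1. *every $\mathbf b\in\Lambda$ with $\xi(\mathbf b)>\xi(\mathbf m)$ belongs to $\mathcal T$;*
2. *every sum $\mathbf b$ of $k$ nonzero elements of $\mathcal T$ satisfies $\xi(\mathbf b)>\xi(\mathbf m)$.*

*Proof.* Each $h\in S$ acts on the $\xi$-coordinate by the increasing map $\bar h(\zeta)=\mu(h)\zeta+\xi(h(\mathbf 0))$. As $\pi(S)$ is an infinite group, $X$ contains generators with $\mu>1$ and generators with $\mu<1$. Among the former, let $x_+$ have the largest fixed point $\zeta_+$ in this action. Among the latter, let $x_-$ have the smallest fixed point $\zeta_-$. Put $\Delta=\zeta_--\zeta_+$.

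Take positive powers $a$ of $x_-$ and $a'$ of $x_+$ with $\mu(aa')=1$. Write $aa'=\tau_{\mathbf c}$, $B=\pi(a')$ and $\nu=\mu(a')>1$. Composing the two maps of the line gives
$$\xi(\mathbf c)=(1-\nu^{-1})\Delta.$$
In particular, $\Delta\ge0$.

We claim that every $\mathbf b\in\Lambda$ with $\xi(\mathbf b)>\Delta$ lies in $\mathcal T$. Put $\mathbf y_n=B^n\mathbf b-\sum_{j=1}^nB^j\mathbf c\in\Lambda$. Then
$$a^n\,\tau_{\mathbf y_n}\,a'^{\,n}=\tau_{\mathbf b},$$
so it suffices to show that $\mathbf y_n\in\mathcal T$ for some $n$. Note that $\nu^{-n}\xi(\mathbf y_n)\to\xi(\mathbf b)-\Delta>0$, while $\eta(\mathbf y_n)$ stays bounded.

Choose finitely many nonzero $\mathbf f_i\in\mathcal T$ that generate the group $\Lambda$ and on which $\eta$ takes both signs. Their real cone $K'$ contains the ray $\{\xi>0,\eta=0\}$ in its interior. Every point of $K'\cap\Lambda$ is a nonnegative integer combination of the $\mathbf f_i$ plus one of the finitely many points of $\Lambda\cap\sum_i[0,1]\mathbf f_i$. Each of these finitely many points is an integer combination of the $\mathbf f_i$. Hence a large multiple $\mathbf f$ of $\sum_i\mathbf f_i$ satisfies $\mathbf f+(K'\cap\Lambda)\subseteq\mathcal T$. For large $n$ we have $\mathbf y_n-\mathbf f\in K'$, and the claim follows.

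If $\Delta=0$, we can take $\mathbf m=\mathbf 0$ and $k=1$.

If $\Delta>0$, choose $\mathbf m$ with $\xi(\mathbf m)\ge\Delta$, which gives property 1. Let $o=(\zeta_++\zeta_-)/2$. Every $x\in X$ satisfies $\bar x(o)>o$. For $\mu(x)\ne1$ this follows from the choice of $\zeta_\pm$, and for $\mu(x)=1$ it holds because $x$ is a translation by a nonzero integer vector of $K$.

Let $\delta=\min_{x\in X}(\bar x(o)-o)$. By monotonicity, every nonempty product $h$ satisfies $\bar h(o)\ge o+\delta$. So $\xi\ge\delta$ on $\mathcal T\setminus\{\mathbf 0\}$, and any $k>\xi(\mathbf m)/\delta$ has property 2. ∎

With these $\mathbf m$ and $k$, we claim that $g\in S$ if and only if one of the following holds:

- $g$ has a $k$-thin factorization;
- some $2$-thin walk from $I$ to $\pi(g)$, of weight $\mathbf w$, has a vertex $\gamma$ with $\xi(\mathbf w+\gamma\mathbf m-g(\mathbf 0))<0$.

Suppose that the second condition holds. Cut the walk at $\gamma$ into products $h,h'\in S$. By Lemma 18, $g=h\tau_{\mathbf b}h'$ for some $\mathbf b\in\Lambda$. Then $g(\mathbf 0)=\mathbf w+\gamma\mathbf b$, so the inequality says that $\xi(\mathbf b)>\xi(\mathbf m)$. By property 1, $\mathbf b\in\mathcal T$, and hence $g\in S$.

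Conversely, suppose that $g\in S$ has no $k$-thin factorization. Then (7) holds. By property 2, the walk for $hh'$ satisfies the inequality at the vertex $\gamma=\pi(h)$. Erase closed subwalks from the part for $h$ and from the part for $h'$ until both parts are simple. This keeps $\gamma$ on the walk. It does not increase $\xi(\mathbf w)$, because the weights of closed walks lie in $K$. The resulting walk is $2$-thin, so the second condition holds.

Both conditions are decidable by Lemma 17. This completes the proof of Theorem 12. ∎

## Appendix C. Proof of Lemma 16

There is a finite set $\mathcal E$ of affine maps of $\mathbb R^2$ with rational coefficients, independent of $m$, such that the value of every path of $\mathcal A$ is a finite sum
$$g(\mathbf y)=\sum_iA^i\varphi_i(\mathbf y),\qquad\varphi_i\in\mathcal E.$$
To see this, start with $\varphi_0=\mathrm{id}$ and all other terms zero. The part of the path inside any one of $\{s\}$, $Q_L$, $\{e\}$, $\{f\}$ shifts the sequence and adds at most one vector from a fixed finite set to each term. The edge $C$ replaces $\varphi_i$ by $P\varphi_i+R\varphi_{-i}$. The edge $C^{-1}$ acts in the same way, by Lemma 6 applied to $C^{-1}$. A path performs each of these six operations at most once.

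For a closed path of length $n\ge1$, one of $\varphi_n,\varphi_{-n}$ in this representation has linear part $I$, and so is nonzero. We enlarge $\mathcal E$ to contain the zero map, the identity, and the constant map with value $\varphi(\mathbf 0)$ for each $\varphi\in\mathcal E$.

We make the following choices, none of which depends on $m$.

1. Choose rational points $\mathbf o_q$ such that $\varphi(\mathbf o_q)\ne\mathbf 0$ for every nonzero $\varphi\in\mathcal E$, and $\varphi(\mathbf o_q)\ne\mathbf o_{q'}$ for every $\varphi\in\mathcal E$ and $q\ne q'$. This excludes only finitely many proper affine subspaces of the space of tuples $(\mathbf o_q)_q$.
2. Choose $0<c<c'$ such that $|\xi|$ and $|\eta|$ lie strictly between $c$ and $c'$ at all points $\varphi(\mathbf o_q)$ with $\varphi\ne0$.
3. Choose a rational form $\psi$ that is nonzero on all vectors $\varphi(\mathbf o_q)-\mathbf o_{q'}$ with $q\ne q'$, and on whose kernel $|\xi/\eta|$ has a value $\sigma>4c'/c$. Taking $\varphi=\mathrm{id}$ gives the first claim of the lemma.
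4. Choose the discs $U_q$ so small that the bounds in step 2 and the nonvanishing in step 3 persist when $\varphi(\mathbf o_q)$ is replaced by $\varphi(\mathbf y)$ with $\mathbf y\in U_q$.

The closed set
$$\Omega=\{|\xi|\le(4c'/c)\,|\eta|\}\ \cup\ \{|\xi|\ge2\sigma|\eta|\}$$
is invariant under scaling and meets $\ker\psi$ only at the origin. So there is $\kappa>0$ with $|\psi(\mathbf z)|\ge\kappa\|\mathbf z\|$ on $\Omega$. Take $m$ so large that the eigenvalue $\lambda$ of $A$ satisfies
$$\lambda\ge1+2c'/c,\qquad \frac{\lambda c}{4c'}\ge2\sigma,\qquad \frac{\kappa\lambda c}{4}\ge\max_q|\psi(\mathbf o_q)|.$$

In both situations of the lemma we can write $\mathbf z=\sum_iA^i\varphi_i(\mathbf y)$ with $\mathbf y\in U_q$, where either $q\ne q'$ or $\varphi_i\ne0$ for some $i\ne0$. In situation 1 this was shown above. In situation 2, the vector $[z]$ is the image of $\mathbf 0$ under loops at $s$. So all $\varphi_i$ can be taken constant, and $q$ can be any state other than $q'$.

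If $\varphi_i=0$ for all $i\ne0$, then $q\ne q'$ and $\mathbf z$ lies in the compact set $\varphi_0(U_q)$. On this set $\psi(\mathbf z-\mathbf o_{q'})$ does not vanish. There are finitely many such sets, so (5) holds on all of them for a small enough $\varepsilon$.

Otherwise, let $i\le j$ be the smallest and largest positions of nonzero terms. By Lemma 5,
$$\left|\frac{\xi(\mathbf z)}{\eta(\mathbf z)}\right|\in\lambda^{i+j}\left[\frac{c}{4c'},\ \frac{4c'}{c}\right].$$
Whether $i+j\le0$ or $i+j\ge1$, this puts $\mathbf z$ in $\Omega$. Since $j\ge1$ or $i\le-1$, Lemma 5 also gives $\|\mathbf z\|\ge\lambda c/2$. Therefore
$$|\psi(\mathbf z-\mathbf o_{q'})|\ge\kappa\|\mathbf z\|-\frac{\kappa\lambda c}{4}\ge\frac{\kappa}{2}\|\mathbf z\|.$$
As $\|\mathbf z\|$ is bounded away from zero, this gives (5) after decreasing $\varepsilon$. ∎
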